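\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\bi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Pathwise large deviations for spin glass dynamics]{Pathwise large deviations for symmetric Langevin spin glass dynamics}
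\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1997 Ben Arous and Guionnet proved a large deviations upper bound for the Langevin dynamics of the symmetric Sherrington--Kirkpatrick model, averaged over Gaussian couplings, at high temperature. We prove the full large deviations principle, at every temperature and on every bounded time interval, for mixed $p$-spin models with a semiconvex one-body potential. The rate function is explicit. It is the same for all couplings that satisfy Lindeberg's condition. The principle persists for arbitrary continuous additive noise and for no noise, and it holds for the correlation and response functions of Gaussian spherical models. The proof applies Tanaka's pathwise McKean--Vlasov theory, in the form given by Coghi, Deuschel, Friz and Maurelli, to the innovation process of the dynamics.
\end{abstract}

\maketitle

\section{Introduction}

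This paper is about the Langevin dynamics of $N$ soft spins with symmetric random couplings,
\begin{equation}\label{eq:langevin}
\left\{\begin{array}{l}
dX^i_t=-U'(X^i_t)\,dt+\partial_i\mathcal H_N(X_t)\,dt+\sigma\,dB^i_t+dW^i_t\\
X^i_0=\zeta^i,
\end{array}\right.\qquad i=1,\dots,N,\quad t\in[0,T].
\end{equation}
The spins are kept in $[-1,1]$ by the potential $U$ or by reflection. The Hamiltonian and its mixture function are
\[
\mathcal H_N(x)=\sum_{p=2}^P\frac{\beta_p}{\sqrt{p!\,N^{p-1}}}\sum_{i_1,\dots,i_p=1}^NJ_{i_1\dots i_p}\,x_{i_1}\cdots x_{i_p},
\qquad \xi(q)=\sum_{p=2}^P\beta_p^2q^p,
\]
with $\beta_p\ge0$ and symmetric random tensors $J$. The $B^i$ are independent Brownian motions, $\sigma\ge0$, and the pairs $(\zeta^i,W^i)$ are i.i.d., with $W^i$ any continuous process. The case $P=2$, $W=0$, $\sigma>0$ is the dynamics proposed by Sompolinsky and Zippelius \cite{SZ} for the Sherrington--Kirkpatrick (SK) model.

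We ask whether the path empirical measure
\[
\mu^N=\frac1N\sum_{i=1}^N\delta_{X^i}
\]
satisfies a large deviations principle (LDP) under the averaged law, that is, the joint law of couplings, noise and initial data.

{\bf Ben Arous--Guionnet:} The mathematical study of \eqref{eq:langevin} began with this question. For the asymmetric model, in which $J_{ij}$ and $J_{ji}$ are independent Gaussians, Ben Arous and Guionnet \cite{BG95} proved an LDP at high temperature or short time. Related results for Glauber dynamics and neural networks are in \cite{Gr,CT}. For the symmetric SK model they obtained only an upper bound \cite{BG97}, again at high temperature. Guionnet \cite{G97} then proved propagation of chaos without restriction on time and temperature. Laws of large numbers are now available for many related dynamics, e.g.\ \cite{CCM,DGPZ}. As far as we know, no large deviations lower bound has been proved for the symmetric dynamics \eqref{eq:langevin} at any temperature.

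{\bf Spherical models:} For $P=2$ the spherical dynamics can be diagonalized, and its large deviations were studied in that way in \cite{BDG01}. For general $P$, Ben Arous, Dembo and Guionnet \cite{BDG06} proved that the correlation and response functions converge to the solution of the Cugliandolo--Kurchan equations. They point out that the response is not a function of $\mu^N$, so that the strategy of \cite{BG95,BG97} does not apply directly. We know of no LDP for $P\ge3$.

{\bf Universality:} For asymmetric couplings, the limit of $\mu^N$ is known to be universal under exponential tails, by Dembo, Lubetzky and Zeitouni \cite{DLZ}. Rates and nonlinear interactions are treated for sub-Gaussian couplings in \cite{AH,To}. For symmetric matrices the results we know are also laws of large numbers, such as \cite{DG} for linear dynamics and \cite{DK} for approximate message passing under a fourth moment tail condition.

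{\bf Tanaka:} Our starting point is an idea of Tanaka \cite{Ta}, developed by Coghi, Deuschel, Friz and Maurelli \cite{CDFM}. A mean field particle system with additive noise is itself a McKean--Vlasov equation, posed on the probability space $\{1,\dots,N\}$. Its empirical measure is therefore a continuous function, the same for all $N$, of the empirical measure of the noise. An LDP then follows from Sanov's theorem and the contraction principle. No exponential moment of a Girsanov density is needed, and hence no smallness condition.

\subsection*{Main ideas}
As it stands, \eqref{eq:langevin} is not a mean field system in the sense of \cite{CDFM}. For Gaussian $J$ it becomes one when written in its own filtration. The conditional expectation of the field $\nabla\mathcal H_N$, given the past of the spins, solves a linear equation which makes sense on any probability space. The remaining noise, the innovation, is a family of independent Brownian motions. Filtering representations of this kind appear in \cite{BG95,AH} for the asymmetric model, and related Gaussian identities in \cite{BDG06}.

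The symmetry of $J$ produces a reaction term. It involves the derivative in $r$ of the correlation between a spin at time $s$ and its driving signal at time $r$. For an empirical measure this derivative does not exist. We therefore freeze the field on a time grid, as in \cite{BG95,DLZ}, and apply Tanaka's argument to the frozen system. The grid is removed at the level of rate functions. There only laws of finite entropy matter, and for these the derivative exists.

For universality we use Lindeberg's replacement on averaged densities, an idea from \cite{DLZ}. The argument there needs independent rows. We avoid this by adding to the frozen fields a small noise whose log-density has bounded derivatives. The operator norm of $J$ may diverge, and we replace it by a norm which only sees delocalized vectors.

\subsection*{Main results}
We prove the following two statements.

\begin{theorem*}[see Theorem \ref{thm:main}]
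Let $U''$ be bounded below. Let the couplings be independent up to symmetry, centered, of unit variance, and satisfy Lindeberg's condition. For all $T$, $\xi$, $\sigma\ge0$ and every law of $(\zeta^1,W^1)$, the measure $\mu^N$ satisfies an LDP with a good rate function. The rate function does not depend on the law of the couplings and has exactly one zero. For $\sigma>0$ it is obtained from the explicit formula \eqref{eq:rate}.
\end{theorem*}

This covers i.i.d.\ couplings with nothing more than a finite variance, and diluted models whose mean degree diverges arbitrarily slowly.

\begin{theorem*}[see Theorem \ref{thm:sphere}]
In the Gaussian soft spherical mixed $p$-spin model, the correlation and integrated response functions satisfy a joint LDP in the uniform topology, for all $T$ and $\xi$. The same holds for the correlation function of the gradient flow.
\end{theorem*}

These results have three limitations. They concern the averaged law, and we prove no quenched lower bound. The lower bound on $U''$, which is also assumed in \cite{AH}, is not among the hypotheses of \cite{BG95}. It holds for the usual examples, such as $-\log(1-x^2)$ plus a polynomial. Finally, for $\sigma=0$ the rate function is given only as a limit of explicit ones.

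\subsection*{Structure of the paper}
Section \ref{sec:main} defines the rate function and states the main theorem. Section \ref{sec:frozen} contains Tanaka's argument for the frozen system. Sections \ref{sec:rates} and \ref{sec:stab} remove the time grid. Section \ref{sec:univ} treats general couplings and completes the proof. Spherical models are in Section \ref{sec:sphere}.

\subsection{Notation}
We write $C_T=C([0,T],\R)$, $C_{T,0}$ for the paths starting at $0$, and $|y|_t=\sup_{s\le t}|y_s|$. The law of $\sigma B^1$ is $\mathbb W_\sigma$, the law of a random variable $Z$ is $\mathcal L(Z)$, and $H(\cdot\mid\cdot)$ is relative entropy.

On a probability space $\Omega$, $\|\cdot\|$ and $\ip\cdot\cdot$ refer to $L^2(\Omega)$. We identify $\R^N$ with $L^2(\Omega_N)$, where $\Omega_N=\{1,\dots,N\}$ carries the uniform measure. Thus $\|x\|^2=\frac1N\sum_ix_i^2$, and the law of an $N$-tuple $z$ on $\Omega_N$ is its empirical measure $L^N(z)$.

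The probability measures on a Polish space carry the $1$-Wasserstein distance $d$ of the metric truncated at $1$. It is complete and induces the weak topology. All LDPs have speed $N$. Given $n$, we set $t_k=kT/n$, $\fl s=t_k$ for $s\in[t_k,t_{k+1})$, $\fl T=t_{n-1}$, and $o_n(y)=\sup_s|y_s-y_{\fl s}|$.

\section{The main result}\label{sec:main}

Let $E=[-1,1]\times C_{T,0}$ and $\cE=E\times C_{T,0}$. For $\bi=(i_1,\dots,i_p)$ put $\hat J_\bi=N^{-(p-1)/2}J_\bi$. With $a_p=p\beta_p/\sqrt{p!}$, the field $G=\nabla\mathcal H_N$ is
\begin{equation}\label{eq:field}
G_i(x)=\sum_{p=2}^Pa_p\sum_{i_2,\dots,i_p}\hat J_{ii_2\dots i_p}\,x_{i_2}\cdots x_{i_p}.
\end{equation}

\begin{assumption}\label{ass}
\begin{enumerate}[label=(\roman*)]
\item $U\in C^2(-1,1)$ and $U''\ge-\lambda$ for some $\lambda\ge0$.
\item The inputs $\theta^i=(\zeta^i,W^i)$ are i.i.d.\ with law $\nu\in\cP(E)$. The families $(\theta^i)$, $(B^i)$ and $J$ are independent.
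\item The $J_\bi$ are invariant under permutations of the indices, otherwise independent, and centered. Their laws may depend on $\bi$ and $N$. The variance is $1$ if the indices are distinct, and otherwise at most a constant $c_0\ge1$. For every $\eta>0$,
\begin{equation}\label{eq:lindeberg}
\lim_{N\to\infty}\frac1N\sum_\bi\E\big[\hat J_\bi^2;\,|\hat J_\bi|>\eta\big]=0,
\end{equation}
where the sum runs over multi-indices of all lengths $2,\dots,P$.
\end{enumerate}
\end{assumption}

We first give a pathwise meaning to the equation of one spin. Let $\tilde U$ be the lower semicontinuous convex function which equals $U(x)+\lambda x^2/2$ on $(-1,1)$ and $+\infty$ outside $[-1,1]$.

\begin{lemma}\label{lem:spin}
For $\theta=(\zeta,w)\in E$ and $y\in C_{T,0}$, the Skorokhod problem
\[
x_t=\zeta+w_t+y_t+\lambda\int_0^tx_s\,ds-k_t,\qquad dk_t\in\partial\tilde U(x_t)\,dt,
\]
has a unique continuous solution $x=S(\theta,y)$, with values in $[-1,1]$. With $K=2e^{2\lambda T}$,
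\begin{equation}\label{eq:S}
|S(\theta,y)-S(\theta',y')|_t\le K\big(|\zeta-\zeta'|+|w-w'|_t+|y-y'|_t\big).
\end{equation}
\end{lemma}

\begin{proof}
By C\'epa's theorem \cite{Ce}, for continuous $z$ with $z_0\in[-1,1]$ there is a unique decomposition $x=z-k$ with $x\in[-1,1]$, $k$ continuous of bounded variation, $k_0=0$ and $dk\in\partial\tilde U(x)dt$. Two such pairs satisfy $(x-x')\,d(k-k')\ge0$. At times $s\le t$ where $k_s-k'_s>|z-z'|_t$ we have $x_s<x'_s$, so $k-k'$ cannot increase there. By symmetry $|k-k'|_t\le|z-z'|_t$, and hence $|x-x'|_t\le2|z-z'|_t$. Picard iteration and Gronwall's lemma take care of the term with $\lambda$.
\end{proof}

\begin{definition}\label{def:sol}
A solution of \eqref{eq:langevin} is a pair $(X,Y)$ such that
\begin{equation}\label{eq:system}
X^i=S(\theta^i,Y^i),\qquad Y^i_t=\sigma B^i_t+\int_0^tG_i(X_s)\,ds,\qquad i=1,\dots,N.
\end{equation}
We set $\pi^N=L^N(\theta,Y)\in\cP(\cE)$, so that $\mu^N=S_\#\pi^N$.
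\end{definition}

Since $G$ is Lipschitz on $[-1,1]^N$, there is a unique solution by \eqref{eq:S}. It agrees with the classical one when $U$ keeps the spins away from $\pm1$.

The \emph{Gaussian model} is the case where $J_\bi$ is Gaussian, with variance equal to the number of permutations that fix $\bi$. It satisfies Assumption \ref{ass}(iii), and $\E\mathcal H_N(x)\mathcal H_N(x')=N\xi(\ip x{x'})$. Differentiating, we find that $(\E G_i(x)G_j(x'))_{ij}$ is the matrix of the operator
\begin{equation}\label{eq:Gamma}
\Gamma(x,x')h=\xi'(\ip x{x'})\,h+\xi''(\ip x{x'})\,\ip xh\,x'.
\end{equation}
This formula makes sense in any Hilbert space, and
\begin{equation}\label{eq:pos}
\Gamma(x,x')^*=\Gamma(x',x),\qquad\sum_{j,l}\ip{h_j}{\Gamma(x_j,x_l)h_l}\ge0.
\end{equation}
Indeed, on $\Omega_N$ the sum is a multiple of a variance, and finitely many vectors embed isometrically in some $L^2(\Omega_N)$.

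Let $\sigma>0$ and $\bar\nu=\nu\otimes\mathbb W_\sigma$. Let $(\theta,Y)$ have law $\pi\in\cP(\cE)$, with first marginal $\pi_E$, and let $\cF_t$ be the completed $\sigma$-field generated by $\theta$ and $Y|_{[0,t]}$. We recall F\"ollmer's theorem \cite{Fo,Le}, applied conditionally on $\theta$.

\begin{lemma}\label{lem:follmer}
We have $H(\pi\mid\bar\nu)<\infty$ if and only if $H(\pi_E\mid\nu)<\infty$ and there is a progressive process $u$ with $\int_0^T\|u_t\|^2dt<\infty$ such that $\sigma^{-1}(Y-\int_0^\cdot u_s\,ds)$ is an $(\cF_t)$-Brownian motion. In that case
\[
H(\pi\mid\bar\nu)=H(\pi_E\mid\nu)+\frac1{2\sigma^2}\int_0^T\|u_t\|^2dt.
\]
\end{lemma}

Suppose $H(\pi\mid\bar\nu)<\infty$. For deterministic $\varphi$,
\begin{equation}\label{eq:Lambda}
\Big\|\int_0^t\varphi_r\,dY_r\Big\|\le\Lambda_t\|\varphi\|_{L^2[0,t]},\qquad\Lambda_t:=\sigma+\Big(\int_0^t\|u_r\|^2dr\Big)^{1/2}.
\end{equation}
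By duality, for $h\in L^2(\Omega)$ the function $r\mapsto\ip h{Y_r}$ is absolutely continuous, and its derivative has norm at most $\Lambda_t\|h\|$ in $L^2[0,t]$. Put $X=S(\theta,Y)$ and $C(s,r)=\ip{X_s}{X_r}$. For $s\le t$ define
\begin{equation}\label{eq:g}
g^t_s=\int_0^t\xi'(C(s,r))\,dY_r+\int_0^t\xi''(C(s,r))\,\partial_r\ip{X_s}{Y_r}\,X_r\,dr.
\end{equation}
This is $\int_0^t\Gamma(X_s,X_r)\,dY_r$, and its second part is the reaction term. By \eqref{eq:pos}, the linear equation
\begin{equation}\label{eq:fredholm}
\sigma^2m^t_s+\int_0^t\Gamma(X_s,X_r)\,m^t_r\,dr=g^t_s,\qquad s\in[0,t],
\end{equation}
has a unique solution in $L^2([0,t];L^2(\Omega))$, and the solution operator has norm at most $\sigma^{-2}$. The equation then defines $m^t_s$ for every $s$. It is $\cF_t$-measurable, because $L^2(\cF_t)$ is invariant under the kernel. We set $b_t=m^t_t$. From \eqref{eq:Lambda},
\begin{equation}\label{eq:bbound}
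\|g^t_s\|+\|b_t\|\le c\,\Lambda_t,
\end{equation}
where $c$ depends only on $\sigma$, $T$, $\xi$ and a bound for $\sup_s\|X_s\|$.

\begin{definition}\label{def:rate}
For $\sigma>0$ let
\begin{equation}\label{eq:rate}
I_\sigma(\pi)=H(\pi_E\mid\nu)+\frac1{2\sigma^2}\int_0^T\|u_t-b_t\|^2\,dt
\end{equation}
if $H(\pi\mid\bar\nu)<\infty$, and $I_\sigma(\pi)=\infty$ otherwise. We define $b^n$ and $I^n_\sigma$ in the same way, with $(X_s)$ replaced by $(X_{\fl s})$ in $C$, \eqref{eq:g} and \eqref{eq:fredholm}.
\end{definition}

The bound \eqref{eq:bbound} holds for $b^n$ uniformly in $n$. We will see in Lemma \ref{lem:rates} that $b$ is the limit of $b^n$, so it has a progressive version.

Call nonnegative random variables $e^{N,n}$ \emph{negligible} if, for every $\delta>0$,
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\frac1N\log\PP(e^{N,n}>\delta)=-\infty.
\]
Sums and square roots of negligible variables are negligible. So is the product of a negligible variable with a locally bounded function of an exponentially tight real sequence. By Chebyshev's inequality, so is the average of $N$ i.i.d.\ copies of a variable $e_n\ge0$ such that $\E e^{Le_n}\to1$ for every $L$. We pass to limits with the following general statement, proved in the appendix.

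\begin{proposition}\label{prop:approx}
Let $Z^N$, $Z^{N,n}$ take values in a complete separable metric space, with $d(Z^N,Z^{N,n})$ negligible. Suppose that each sequence $(Z^{N,n})_N$ satisfies an LDP with a good rate function $I^n$ which has exactly one zero. Then $Z^N$ satisfies an LDP with the good rate function
\begin{equation}\label{eq:gammalim}
I(z)=\sup_{\delta>0}\ \liminf_{n\to\infty}\ \inf_{d(z,z')<\delta}I^n(z'),
\end{equation}
and $I$ has exactly one zero.
\end{proposition}

Here is our main result.

\begin{theorem}\label{thm:main}
Let $T>0$ and $\sigma\ge0$, and let Assumption \ref{ass} hold.
\begin{enumerate}[label=(\roman*)]
\item $\pi^N$ satisfies an LDP on $\cP(\cE)$ with a good rate function $I_\sigma$, which does not depend on the law of $J$.
\item For $\sigma>0$, $I_\sigma$ is given by \eqref{eq:rate}. For $\sigma=0$ it is given by \eqref{eq:gammalim} with $I^n=I_{1/n}$.
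\item $I_\sigma$ has exactly one zero $\pi^*$, and $\pi^N\to\pi^*$ almost surely.
\item $\mu^N$ satisfies an LDP on $\cP(C_T)$ with the good rate function $\inf\{I_\sigma(\pi):S_\#\pi=\mu\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the setting of \cite{BG97}, $W=0$, $\sigma>0$, and a free spin never touches $\pm1$. Under every law of finite entropy we then have $Y=X-X_0+\int_0^\cdot U'(X_s)ds$. So at most one $\pi$ contributes to the infimum in (iv), and \eqref{eq:rate} is the rate function of $\mu^N$ itself.
\end{remark}

\begin{remark}
Condition \eqref{eq:lindeberg} is the natural one. For $P=2$ and identically distributed couplings, Feller's theorem shows that it is needed already for $G_1(1,\dots,1)$ to have the same limit law as in the Gaussian model.
\end{remark}

\section{Frozen fields and Tanaka's argument}\label{sec:frozen}

In this section we fix $n$ and $\sigma>0$ and work in the Gaussian model. We study the system
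\begin{equation}\label{eq:frozen}
X^i=S(\theta^i,Y^i),\qquad Y^i_t=\sigma B^i_t+\int_0^tG_i(X_{\fl s})\,ds,
\end{equation}
and its empirical measure $\pi^{N,n}=L^N(\theta,Y)$.

Let $t\in[t_k,t_{k+1})$. For $j,l\le k$ write $x_j=X_{t_j}$, $C_{jl}=\ip{x_j}{x_l}$ and $\Delta_lY=Y_{t\wedge t_{l+1}}-Y_{t_l}$. With frozen $X$, equation \eqref{eq:fredholm} becomes
\begin{equation}\label{eq:finite}
(\sigma^2+\boldsymbol\Gamma\mathsf D)\,m=\boldsymbol\Gamma\,\Delta Y,\qquad b^n_t=m_k,
\end{equation}
where $\boldsymbol\Gamma=(\Gamma(x_j,x_l))_{j,l\le k}$ and $\mathsf D=\operatorname{diag}(t\wedge t_{l+1}-t_l)$. It makes sense for arbitrary vectors $x_j,\Delta_lY$ of a Hilbert space.

\begin{lemma}\label{lem:drift}
There are continuous functions $\alpha_l,\alpha_{jlr}$ of $t\in[t_k,t_{k+1}]$ and of the positive semidefinite matrix $C$, the same for all Hilbert spaces, such that
\begin{equation}\label{eq:drift}
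b^n_t=\sum_{l\le k}\alpha_l(t,C)\,\Delta_lY+\sum_{j,l,r\le k}\alpha_{jlr}(t,C)\,\ip{x_l}{\Delta_rY}\,x_j.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf K$ be the scalar matrix $(\xi'(C_{jl}))$, which is positive semidefinite by the Schur product theorem. For a tuple of vectors $h$ and a real matrix $M$, put
\[
(\mathsf Vh)_{jl}=\ip{x_j}{h_l},\qquad(\mathsf V^*M)_l=\sum_jM_{jl}x_j,\qquad(\mathsf TM)_{lj}=\xi''(C_{jl})M_{jl}.
\]
Then $\boldsymbol\Gamma=\mathsf K+\mathsf V^*\mathsf T\mathsf V$. A product of two nonnegative operators has nonnegative spectrum, so $\mathsf A=\sigma^2+\mathsf K\mathsf D$ and $\sigma^2+\boldsymbol\Gamma\mathsf D$ are invertible. Hence so is the finite-dimensional operator $\mathsf M=1+\mathsf T\mathsf V\mathsf D\mathsf A^{-1}\mathsf V^*$, and Woodbury's identity gives
\[
m=\big(\mathsf A^{-1}-\mathsf A^{-1}\mathsf V^*\mathsf M^{-1}\mathsf T\mathsf V\mathsf D\mathsf A^{-1}\big)(\mathsf K+\mathsf V^*\mathsf T\mathsf V)\,\Delta Y.
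\]
For a scalar matrix $\mathsf A'$, the entries of $\mathsf V\mathsf A'\mathsf V^*$ are polynomials in $\mathsf A'$ and $C$, and $(\mathsf V\mathsf A'\Delta Y)_{jl}=\sum_r\mathsf A'_{lr}\ip{x_j}{\Delta_rY}$. Thus $\mathsf A^{-1}$ and $\mathsf M^{-1}$ are continuous in $(t,C)$, and expanding the product gives \eqref{eq:drift}.
\end{proof}

Let $\cP_1$ be the set of $\pi\in\cP(\cE)$ with $\E_\pi|Y|_T<\infty$. We give it the $1$-Wasserstein distance of the metric which is truncated in $\theta$ but not in $y$. The spins are bounded, so for $\pi\in\cP_1$ we may read the scalar products in \eqref{eq:drift} as expectations under $\pi$. This defines a non-anticipative drift $b^n_t(\theta,y;\pi)$, which is Lipschitz in $y$ and satisfies
\begin{equation}\label{eq:growth}
|b^n_t(\theta,y;\pi)|\le c_n\big(|y|_t+\E_\pi|Y|_t\big).
\end{equation}
On an arbitrary probability space, consider the McKean--Vlasov equation with input $(\theta,Z)$,
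\begin{equation}\label{eq:mkv}
Y_t=Z_t+\int_0^tb^n_s\big(\theta,Y;\mathcal L(\theta,Y)\big)\,ds.
\end{equation}
As in \cite[Section 4]{CDFM}, the input is recovered from the solution by the map
\[
f^\pi(\theta,y)=\Big(\theta,\ y-\int_0^\cdot b^n_s(\theta,y;\pi)\,ds\Big).
\]

\begin{lemma}\label{lem:tanaka}
If $\mathcal L(\theta,Z)\in\cP_1$, then \eqref{eq:mkv} has a unique solution with $\E|Y|_T<\infty$. The map
\[
\Psi^n:\cP_1\to\cP_1,\qquad\mathcal L(\theta,Z)\mapsto\mathcal L(\theta,Y),
\]
is well defined, continuous and bijective, with inverse $\pi\mapsto f^\pi_\#\pi$.
\end{lemma}

\begin{proof}
Suppose $Y$ is known on $[0,t_k]$. This determines $x_0,\dots,x_k$ and $C$. On $[t_k,t_{k+1}]$ the increment $\Delta_t=Y_t-Y_{t_k}$ has to solve
\[
\Delta_t=F_t+\int_{t_k}^t\Big(\alpha_k(s,C)\Delta_s+\sum_{j,l\le k}\alpha_{jlk}(s,C)\,\E[x_l\Delta_s]\,x_j\Big)ds,
\]
where $F$ collects $Z_t-Z_{t_k}$ and the terms with earlier increments. This equation is linear with bounded coefficients. Picard iteration gives a unique solution in $L^1(\Omega;C[t_k,t_{k+1}])$. The solution is a Borel function of the input, and this function depends only on the law of the input. So $\Psi^n$ is well defined.

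A convergent sequence in $\cP_1$ can be realized on one space, with $\theta^m\to\theta$ a.s.\ and $\E|Z^m-Z|_T\to0$. Assume $\E|Y^m-Y|_{t_k}\to0$. By \eqref{eq:S}, the bounded variables $x^m_j$, $j\le k$, converge in probability. Hence $C^m\to C$ and $F^m\to F$ in $L^1$. By dominated convergence, $\Delta$ solves the $m$-th equation up to a remainder which tends to $0$ in $L^1$. Gronwall's lemma gives $\E|Y^m-Y|_{t_{k+1}}\to0$, and continuity follows by induction.

Finally, a pair $(\theta,Y)$ with law $\pi\in\cP_1$ solves \eqref{eq:mkv} for exactly one input, namely $f^\pi(\theta,Y)$.
\end{proof}

The next lemma removes the disorder.

\begin{lemma}\label{lem:innov}
There is an $N$-dimensional standard Brownian motion $\hat B$, independent of $(\theta^i)_{i\le N}$, such that $\pi^{N,n}=\Psi^n(L^N(\theta,\sigma\hat B))$ almost surely.
\end{lemma}

\begin{proof}
Write $G(x)=A(x)\mathsf g$, where $\mathsf g$ is a standard Gaussian vector and the deterministic matrices $A(x)$ satisfy $A(x)A(x')^\top=\Gamma(x,x')$. Let $\mathcal G_t$ be generated by all $\theta^i$ and $Y^i|_{[0,t]}$. Then $A_r:=A(X_{\fl r})$ is $\mathcal G_r$-measurable. Apply the Cameron--Martin formula on each interval of the grid. Given $(\theta,\mathsf g)$, the law of $Y|_{[0,t]}$ has the density
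\[
\exp\Big(\frac1{\sigma^2}\int_0^t\mathsf g^\top A_r^\top dY_r-\frac1{2\sigma^2}\int_0^t\mathsf g^\top A_r^\top A_r\mathsf g\,dr\Big)
\]
with respect to $\mathbb W_\sigma^{\otimes N}$. By Bayes' formula, $\mathsf g$ is Gaussian given $\mathcal G_t$, and its mean $\bar{\mathsf g}$ solves
\[
\sigma^2\bar{\mathsf g}+\int_0^tA_r^\top A_r\bar{\mathsf g}\,dr=\int_0^tA_r^\top dY_r.
\]
Multiplying by $A_{t_j}$, we see that $m_j=A_{t_j}\bar{\mathsf g}$ solves \eqref{eq:finite} in $L^2(\Omega_N)$. By Lemma \ref{lem:drift},
\[
\E[G_i(X_{\fl t})\mid\mathcal G_t]=b^n_t(\theta^i,Y^i;\pi^{N,n}).
\]
Therefore the processes $\hat B^i=\sigma^{-1}(Y^i-\int_0^\cdot b^n_s(\theta^i,Y^i;\pi^{N,n})ds)$ are continuous $(\mathcal G_t)$-martingales with brackets $\delta_{ij}t$. By L\'evy's theorem, $\hat B$ is a Brownian motion independent of $\mathcal G_0$. For each realization, the definition of $\hat B$ is equation \eqref{eq:mkv} on $\Omega_N$ with input $(\theta,\sigma\hat B)$.
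\end{proof}

\begin{proposition}\label{prop:frozen}
The sequence $(\pi^{N,n})_N$ satisfies an LDP on $\cP(\cE)$ with the good rate function $I^n_\sigma$, which has exactly one zero.
\end{proposition}

\begin{proof}
Sanov's theorem holds in the $1$-Wasserstein topology, with a good rate function, when the distance to a point has all exponential moments \cite{WWW}. This applies to $L^N(\theta,\sigma\hat B)$ in $\cP_1$. By Lemmas \ref{lem:tanaka} and \ref{lem:innov} and the contraction principle, $\pi^{N,n}$ satisfies an LDP with the good rate function equal to $H(f^\pi_\#\pi\mid\bar\nu)$ on $\cP_1$ and to $\infty$ elsewhere. Its only zero is $\Psi^n(\bar\nu)$.

It remains to compute this entropy. Let $(\theta,Y)$ have law $\pi\in\cP_1$ and put $(\theta,Z)=f^\pi(\theta,Y)$. The drift is non-anticipative and Lipschitz in $y$, so the two pairs generate the same filtration. If either pair has finite entropy, then $|Y|_T\in L^2$, by Lemma \ref{lem:follmer}, \eqref{eq:growth} and Gronwall's lemma. In that case $b^n$ is square integrable. By Lemma \ref{lem:follmer}, both pairs then have finite entropy, and the drift of $Z$ is $u-b^n$. Hence $H(f^\pi_\#\pi\mid\bar\nu)=I^n_\sigma(\pi)$.
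\end{proof}

\section{Convergence of the rate functions}\label{sec:rates}

Let $\sigma>0$. Definition \ref{def:rate} and the next lemma use only that $X$ is adapted and that $s\mapsto X_s$ is continuous in $L^2$. We will need this generality in Section \ref{sec:sphere}.

\begin{lemma}\label{lem:rates}
\begin{enumerate}[label=(\roman*)]
\item $H(\pi\mid\bar\nu)\le c(1+I^n_\sigma(\pi))$, where $c$ depends only on $\sigma$, $T$, $\xi$ and a bound for $\sup_s\|X_s\|$.
\item $I^n_\sigma(\pi)\to I_\sigma(\pi)$ for every $\pi$.
\item Let $(\theta^n,Y^n)$ and $(\theta,Y)$ be defined on one space, with laws $\pi^n,\pi$ and spin processes $X^n,X$. Suppose that, along a sequence $n\to\infty$, $(\theta^n,Y^n)\to(\theta,Y)$ a.s.\ and $\sup_s\|X^n_s-X_s\|\to0$. Then $\liminf I^n_\sigma(\pi^n)\ge I_\sigma(\pi)$ along this sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we may assume $H(\pi\mid\bar\nu)<\infty$, since otherwise all terms are infinite.

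(i) By \eqref{eq:bbound}, $\Lambda_t^2\le2\sigma^2+8\sigma^2I^n_\sigma(\pi)+c\int_0^t\Lambda_s^2ds$. Apply Gronwall's lemma and Lemma \ref{lem:follmer}.

(ii) For $h\in L^2(\Omega)$, definition \eqref{eq:g} reads
\begin{equation}\label{eq:dual}
\ip h{g^t_s}=\Big\langle h,\int_0^t\xi'(C(s,r))\,dY_r\Big\rangle+\Big\langle X_s,\int_0^t\xi''(C(s,r))\ip h{X_r}\,dY_r\Big\rangle.
\end{equation}
Both integrands are deterministic. Let $\kappa_n=\sup_s\|X_s-X_{\fl s}\|$, which tends to $0$. By \eqref{eq:Lambda}, freezing $X$ changes $g^t_s$ by at most $c\Lambda_T\kappa_n$ in norm. It changes the kernel of \eqref{eq:fredholm} by at most $c\kappa_n$ in operator norm. The solution operators are bounded by $\sigma^{-2}$, so $\sup_t\|b^n_t-b_t\|\to0$.

(iii) Passing to a subsequence, we may assume that $I^n_\sigma(\pi^n)$ has a finite limit. A superscript $n$ now marks the frozen objects built from $\pi^n$. By (i), the entropies and the numbers $\Lambda^n_T$ are bounded. By lower semicontinuity, $H(\pi\mid\bar\nu)<\infty$.

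The variables $Y^n_t$ are bounded in $L^2$ and converge a.s., so they converge weakly in $L^2$. By \eqref{eq:Lambda} and approximation with step functions, $\int\varphi^ndY^n\to\int\varphi\,dY$ weakly whenever $\varphi^n\to\varphi$ in $L^2[0,T]$. In \eqref{eq:dual} these integrals are paired with $h$ and with $X^n_{\fl s}$, which converges strongly. Hence $g^{n,t}_s\to g^t_s$ weakly, with bounded norms. The kernels converge in operator norm, uniformly in $(s,r)$. Therefore $m^{n,t}\to m^t$ weakly in $L^2([0,t];L^2(\Omega))$. Equation \eqref{eq:fredholm} at $s=t$ now shows that $b^n_t\to b_t$ weakly for every $t$, again with bounded norms.

Let $\psi_t=\sum_j\psi_j(\theta,Y|_{[0,s_j]})1_{(s_j,s_{j+1}]}(t)$ be a finite sum with bounded continuous $\psi_j$. Let $\psi^n$ be the same functional of $(\theta^n,Y^n)$. Then $\psi^n_t\to\psi_t$ strongly, and
\[
\int_0^T\ip{\psi^n_t}{u^n_t}dt=\E\int_0^T\psi^n_t\,dY^n_t\ \longrightarrow\ \E\int_0^T\psi_t\,dY_t=\int_0^T\ip{\psi_t}{u_t}dt.
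\]
The inequality $\|v\|^2\ge2\ip{\psi^n_t}v-\|\psi^n_t\|^2$ gives
\[
\liminf_n\int_0^T\|u^n_t-b^n_t\|^2dt\ge\int_0^T\big(2\ip{\psi_t}{u_t-b_t}-\|\psi_t\|^2\big)dt.
\]
Such $\psi$ are dense among the square integrable progressive processes, so we may let $\psi\to u-b$. The term $H(\pi_E\mid\nu)$ is lower semicontinuous, and (iii) follows.
\end{proof}

\section{Pathwise stability}\label{sec:stab}

We return to general couplings and $\sigma\ge0$. By \eqref{eq:lindeberg} we can choose $\eta=\eta_N\to0$, $\eta\le1$, so slowly that for large $N$
\begin{equation}\label{eq:eta}
\sum_\bi\E\big[\hat J_\bi^2;\,|\hat J_\bi|>\eta\big]\le\eta^3N.
\end{equation}
Let $\bar J_\bi=\hat J_\bi1_{\{|\hat J_\bi|\le\eta\}}$. Since the couplings are centered,
\begin{equation}\label{eq:trunc}
\sum_\bi\PP(|\hat J_\bi|>\eta)\le\eta N,\qquad\sum_\bi|\E\bar J_\bi|\le\eta^2N.
\end{equation}
Let $\bar G$ be the field \eqref{eq:field} with $\bar J$ in place of $\hat J$. Let $\cB$ be the set of sites which occur in some $\bi$ with $|\hat J_\bi|>\eta$. Then $G_i=\bar G_i$ for $i\notin\cB$.

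Put $\eps=\eta^{1/(2P)}$ and define the norm $\|x\|_*=\max(\|x\|,\eps\max_i|x_i|)$ on $\R^N$. Let
\[
\cN_p=\sup_{\|x^1\|_*,\dots,\|x^p\|_*\le1}\frac1N\Big|\sum_{i_1,\dots,i_p}\bar J_{i_1\dots i_p}x^1_{i_1}\cdots x^p_{i_p}\Big|,\qquad\cN=\sum_{p=2}^P(p-1)a_p\cN_p.
\]
The cube lies in the unit ball of $\|\cdot\|_*$. A telescoping sum therefore gives
\begin{equation}\label{eq:lip}
\ip v{\bar G(x)-\bar G(x')}\le\cN\,\|v\|_*\|x-x'\|_*,\qquad v\in\R^N,\quad x,x'\in[-1,1]^N.
\end{equation}

\begin{lemma}\label{lem:norm}
The proportion $|\cB|/N$ is negligible, and $\cN$ is exponentially tight.
\end{lemma}

\begin{proof}
The number of unordered $\bi$ with $|\hat J_\bi|>\eta$ is a sum of independent indicators with mean at most $\eta N$. For $\delta>\eta$, it exceeds $\delta N$ with probability at most $(e\eta/\delta)^{\delta N}$. Each such $\bi$ contributes at most $P$ sites, which proves the first claim.

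Fix $x^1,\dots,x^p$ in the unit ball and put $c_\bi=x^1_{i_1}\cdots x^p_{i_p}$. Then $|c_\bi|\le\eta^{-1/2}$ and $\sum c_\bi^2\le N^p$. Group the terms of $\Sigma=\sum\bar J_\bi c_\bi$ by unordered index. We get independent summands, bounded by $P!\,\eta^{1/2}$, with total variance at most $P!\,c_0N$. Also $|\E\Sigma|\le N$ by \eqref{eq:trunc}. Since $\eta\to0$, Bernstein's inequality gives, for fixed $L$ and uniformly in the vectors,
\[
\PP\big(|\Sigma|>(L+1)N\big)\le2\exp\Big(-\frac{L^2N}{2P!\,c_0+o(1)}\Big).
\]
The unit ball has a $1/(2p)$-net, in its own norm, with at most $(1+4p)^N$ points. By multilinearity, $\cN_p$ is at most twice the maximum over this net. A union bound finishes the proof.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $(X,Y)$ solve \eqref{eq:system}, and let $\ell(s)=s$ or $\ell(s)=\fl s$. Let $\tilde Y^i\in C_{T,0}$ be random paths depending on $(N,n)$, and put $\tilde X^i=S(\theta^i,\tilde Y^i)$. Suppose that
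\[
\tilde Y^i_t=\sigma B^i_t+\int_0^t\bar G_i(\tilde X_{\ell(s)})\,ds+r^i_t\qquad\text{for }i\notin\cB,
\]
where $\frac1N\sum_i1\wedge|r^i|_T$ is negligible. Then $d(\pi^N,L^N(\theta,\tilde Y))$ is negligible.
\end{proposition}

\begin{proof}
Let $D_i(t)=1\wedge|Y^i-\tilde Y^i|_t$ and $e_i=1\wedge|r^i|_T+1_\cB(i)$. The distance in question is at most $\|D(T)\|$, and $\|e\|$ is negligible. For every $i$,
\[
D_i(t)\le e_i+\int_0^t\big|\bar G_i(X_s)-\bar G_i(\tilde X_{\ell(s)})\big|\,ds.
\]
Multiply by $D_i(t)$, average over $i$, and use \eqref{eq:lip} with $v_i=\pm D_i(t)$. This gives
\[
\|D(t)\|^2\le\max(\|D(t)\|,\eps)\Big(\|e\|+\cN\int_0^t\|X_s-\tilde X_{\ell(s)}\|_*\,ds\Big).
\]
By \eqref{eq:S} and $K\ge2$, we have $|X^i-\tilde X^i|_s\le KD_i(s)$. With $\kappa=\sup_s\|X_s-X_{\fl s}\|$ we obtain
\[
\|D(t)\|\le\eps+\|e\|+\cN\int_0^t\big(2\eps+\kappa+K\|D(s)\|\big)ds.
\]
By Gronwall's lemma and Lemma \ref{lem:norm}, it suffices to show that $\kappa$ is negligible.

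Let $v_s$ be the vector $\bar G(X_s)$ with its entries clipped to $[-1/\eps,1/\eps]$. Then
\[
q_s:=\ip{v_s}{\bar G(X_s)}=\|v_s\|^2+\frac1{\eps N}\sum_i|\bar G_i(X_s)-v^i_s|.
\]
Since $\bar G(0)=0$, \eqref{eq:lip} gives $q_s\le\cN\max(\sqrt{q_s},1)$, and so $q_s\le1+\cN^2$. For $i\notin\cB$ we can thus write $Y^i=\sigma B^i+V^i+R^i$, where $V^i=\int_0^\cdot v^i_sds$ and
\[
\frac1N\sum_i\int_0^T|\dot V^i_s|^2ds\le T(1+\cN^2),\qquad\frac1N\sum_{i\notin\cB}|R^i|_T\le\eps T(1+\cN^2).
\]
For $L>0$ define
\[
\omega^i_{n,L}=\sup\Big\{o_n\big(S(\theta^i,\sigma B^i+V)\big):V\in C_{T,0},\ \int_0^T|\dot V_s|^2ds\le L\Big\}.
\]
These variables are i.i.d.\ and bounded by $2$. They tend to $0$ as $n\to\infty$, because the supremum runs over a compact set of paths. So their average is negligible for each $L$. By Markov's inequality on $\Omega_N$ and \eqref{eq:S},
\[
\frac{\kappa^2}2\le\frac1N\sum_io_n(X^i)\le\frac1N\sum_i\omega^i_{n,L}+2T(1+\cN^2)\Big(\frac1L+K\eps\Big)+\frac{2|\cB|}N.
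\]
Choose first a bound for $\cN$, then $L$, then $n$. This shows that $\kappa$ is negligible.
\end{proof}

\section{Universality and proof of the main result}\label{sec:univ}

Let $\tau^i_k$ be i.i.d.\ variables, independent of everything else, with density $\varrho(x)$ proportional to $1/\cosh x$. The first three derivatives of $\log\varrho$ are bounded. Define recursively
\begin{equation}\label{eq:dither}
z_{t_k}=\bar G(\tilde X_{t_k})+\frac{\tau_k}n,\qquad\tilde Y^i_t=\sigma B^i_t+\int_0^tz^i_{\fl s}\,ds,\qquad\tilde X^i=S(\theta^i,\tilde Y^i),
\end{equation}
for $0\le k<n$, and put $\tilde\pi^{N,n}=L^N(\theta,\tilde Y)$.

\begin{lemma}\label{lem:swap}
Let $J$ and $J'$ satisfy Assumption \ref{ass}, and let \eqref{eq:eta} hold for both with the same $\eta_N$. For fixed $n$, the two laws of $\tilde\pi^{N,n}$ are equivalent, and the logarithm of the density is bounded by $c_n(\eta_NN+1)$ in absolute value.
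\end{lemma}

\begin{proof}
Condition on $(\theta,B)$. Then $x_k=\tilde X_{t_k}\in[-1,1]^N$ is a function of $z_{t_0},\dots,z_{t_{k-1}}$ which does not involve the couplings. Hence $z\in\R^{Nn}$ has the density
\[
\E_J\prod_{k<n}\prod_{i\le N}n\,\varrho\big(n(z^i_{t_k}-\bar G_i(x_k))\big),
\]
in which $z$ and the $x_k$ are held fixed. It suffices to compare these densities pointwise.

We replace $\bar J_\bi$ by $\bar J'_\bi$, one unordered index at a time. Let $F(a)$ be the above expectation when the current coupling is set equal to $a$. This coupling enters at most $Pn$ factors, through arguments that are affine in $a$ with slope at most $cn$. Therefore
\[
|F'|+|F''|+|F'''|\le c_nF,
\]
uniformly in $N$, $z$ and the $x_k$. In particular $|\log(F(a)/F(0))|\le c_n$ for $|a|\le1$. Taylor's formula at $0$ gives
\[
\Big|\log\frac{\E F(\bar J_\bi)}{\E F(\bar J'_\bi)}\Big|\le c_n\Big(|\E\bar J_\bi|+|\E\bar J'_\bi|+\big|\E\bar J_\bi^2-\E(\bar J'_\bi)^2\big|+\eta\,\E\big[\bar J_\bi^2+(\bar J'_\bi)^2\big]\Big).
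\]
Now sum over $\bi$. The first two terms contribute $O(\eta^2N)$ by \eqref{eq:trunc}. The last one contributes $O(\eta N)$. In the third, multi-indices with distinct entries contribute $O(\eta^3N)$ by \eqref{eq:eta}. There are $O(N^{p-1})$ other multi-indices of length $p$, and each contributes $O(N^{1-p})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The Gaussian model with $\sigma>0$.} Proposition \ref{prop:stab}, with $\ell(s)=\fl s$ and $r=0$, shows that $d(\pi^N,\pi^{N,n})$ is negligible. By Propositions \ref{prop:frozen} and \ref{prop:approx}, $\pi^N$ satisfies an LDP. Its good rate function $I$ is given by \eqref{eq:gammalim} with $I^n=I^n_\sigma$ and has exactly one zero. Lemma \ref{lem:rates}(ii) gives $I\le I_\sigma$.

Conversely, by \eqref{eq:gammalim} there are $\pi^n\to\pi$, along a subsequence, with $\limsup I^n_\sigma(\pi^n)\le I(\pi)$. Skorokhod's representation theorem, \eqref{eq:S} and bounded convergence provide the hypotheses of Lemma \ref{lem:rates}(iii). Hence $I_\sigma\le I$.

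\emph{The Gaussian model with $\sigma=0$.} Approximate by the system with noise level $1/n$. Proposition \ref{prop:stab} applies with $\ell(s)=s$ and $r=B/n$. The previous step and Proposition \ref{prop:approx} give the LDP, the formula for $I_0$ and the uniqueness of its zero.

\emph{General couplings.} The system \eqref{eq:dither} satisfies the hypotheses of Proposition \ref{prop:stab}, with i.i.d.\ remainders such that $\E|r^i|_T\le c/n$. Let $F$ be bounded and Lipschitz on $\cP(\cE)$. For $\delta>0$,
\[
\E e^{NF(\pi^N)}\le e^{N\delta\operatorname{Lip}(F)}\,\E e^{NF(\tilde\pi^{N,n})}+e^{N\sup|F|}\,\PP\big(d(\pi^N,\tilde\pi^{N,n})>\delta\big),
\]
and the same holds with the two measures exchanged. Hence
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\frac1N\Big|\log\E e^{NF(\pi^N)}-\log\E e^{NF(\tilde\pi^{N,n})}\Big|=0.
\]
This holds both for $J$ and for the Gaussian model. Lemma \ref{lem:swap}, and Varadhan's lemma for the Gaussian model, now give
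\[
\lim_{N\to\infty}\frac1N\log\E e^{NF(\pi^N)}=\sup_\pi\big(F(\pi)-I_\sigma(\pi)\big).
\]
For a good rate function, this limit for all bounded Lipschitz $F$ implies the LDP \cite[Theorem 1.2.3 and Corollary 1.2.5]{DE}. This proves (i) and (ii). The convergence in (iii) follows from the upper bound and the Borel--Cantelli lemma, and (iv) from the contraction principle.
\end{proof}

\section{Spherical models}\label{sec:sphere}

We now take the Gaussian model with the soft spherical constraint of \cite{BDG06},
\begin{equation}\label{eq:sphere}
dX_t=-\phi(\|X_t\|^2)X_t\,dt+dW_t+dY_t,\qquad Y_t=\sigma B_t+\int_0^tG(X_s)\,ds.
\end{equation}
Here $\phi$ is locally Lipschitz on $[0,\infty)$, and $\phi(r)/r^{P/2-1}\to\infty$ as $r\to\infty$. The process $W$ has law $\mathbb W_{\sigma'}^{\otimes N}$ with $\sigma'\ge0$. We assume that $\|X_0\|=1$ and that $X_0,W,B,J$ are independent. The correlation and integrated response functions are
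\[
C_N(s,t)=\ip{X_s}{X_t},\qquad\chi_N(s,t)=\ip{X_s}{W_t}.
\]
The spins are unbounded, so these are not weakly continuous functions of the empirical measure. We therefore run Tanaka's argument with Gram kernels in place of laws.

Let $\mathbb T$ be the disjoint union of a point and two copies of $[0,T]$. Let $\mathcal Q$ be the set of Gram kernels of families $(e,(W_t),(Y_t))$ in a Hilbert space, where $\|e\|=1$ and $W,Y$ are continuous curves starting at $0$. It is a closed subset of $C(\mathbb T^2)$. Let $Q^N\in\mathcal Q$ be the kernel of $(X_0,W,Y)$ in $L^2(\Omega_N)$. To any such family we attach the solution of
\begin{equation}\label{eq:hilbert}
X_t=e-\int_0^t\phi(\|X_s\|^2)X_s\,ds+W_t+Y_t.
\end{equation}

\begin{lemma}\label{lem:gram}
\begin{enumerate}[label=(\roman*)]
\item Equation \eqref{eq:hilbert} has a unique solution. It is a locally Lipschitz function of $(e,W,Y)$ in the uniform norm, and $\|X_t\|\le c(1+\sup_{s\le t}\|W_s+Y_s\|)$. The vector $X_t$ lies in the closed span of $e$ and $W_s,Y_s$, $s\le t$.
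\item If $Q^m\to Q$ in $\mathcal Q$, there are families with these kernels, in one Hilbert space, which converge uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The drift is Lipschitz on bounded sets. With $w=W+Y$ we have $\frac12\frac d{dt}\|X-w\|^2=-\phi(\|X\|^2)\ip X{X-w}$. This is nonpositive once $\|X\|$ exceeds $\sup\|w\|$ and a constant, which gives the bound. The rest follows from Picard iteration and Gronwall's lemma.

(ii) Fix a family $(v_a)_{a\in\mathbb T}$ with kernel $Q$ in an infinite-dimensional space, and let $\delta>0$. By equicontinuity there is a finite set $F\subset\mathbb T$ with the following property: each $a\in\mathbb T$ has an $a'\in F$ such that, for all the kernels, the vectors indexed by $a$ and $a'$ are within $\delta$. Write $(v_a)_{a\in F}$ as the image of the columns of $(Q|_{F^2})^{1/2}$ under a linear isometry. Apply the same isometry to the columns of $(Q^m|_{F^2})^{1/2}$, and extend to a family $v^m$ with kernel $Q^m$. The square root is continuous, so $\limsup_m\sup_a\|v^m_a-v_a\|\le2\delta$. Now let $\delta\to0$ slowly with $m$.
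\end{proof}

Every $Q\in\mathcal Q$ is the kernel of $(1,W,Y)$ for a unique Gaussian law $\gamma_Q$ of $(W,Y)$, in general not centered. For $\sigma>0$ we define $I_\sigma(\gamma_Q)$ and $I^n_\sigma(\gamma_Q)$ by Definition \ref{def:rate}, with $\theta=(1,W)$, $\nu=\delta_1\otimes\mathbb W_{\sigma'}$, and $X$ the solution of \eqref{eq:hilbert} in $L^2(\gamma_Q)$. The value is $\infty$ if $\gamma_Q$ has no continuous version.

\begin{theorem}\label{thm:sphere}
For all $T$, $\xi$ and $\sigma,\sigma'\ge0$, the kernel $Q^N$ satisfies an LDP on $\mathcal Q$ with a good rate function which has exactly one zero. For $\sigma>0$ the rate function is $Q\mapsto I_\sigma(\gamma_Q)$. For $\sigma=0$ it is given by \eqref{eq:gammalim} with $I^n(Q)=I_{1/n}(\gamma_Q)$. The pair $(C_N,\chi_N)$ is a fixed continuous function of $Q^N$, and so satisfies an LDP in the uniform topology.
\end{theorem}

The choice $(\sigma,\sigma')=(0,1)$ gives the pair studied in \cite{BDG06}, and $(0,0)$ gives the gradient flow. For $(1,0)$ the kernel $Q^N$ is determined by $C_N$, so \eqref{eq:rate} is an explicit rate function for the correlation alone.

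\begin{proof}
The last assertion follows from Lemma \ref{lem:gram}. By rotation invariance we may take $X_0=(1,\dots,1)$. Let first $\sigma>0$.

\emph{Step 1: the input.} The kernel of $(X_0,W,\sigma B)$ is an average of i.i.d.\ terms. On finitely many times, Cram\'er's theorem for the first and second moments of a Gaussian sample gives an LDP. Its rate is the relative entropy of the Gaussian law with those moments. The supremum over finite sets of times is $H(\gamma_Q\mid\bar\nu)$. By Fernique's theorem, the squared $\frac14$-H\"older norm of Brownian motion has a finite exponential moment. So the kernels are exponentially tight in $\mathcal Q$. The Dawson--G\"artner theorem and the inverse contraction principle \cite[Theorem 4.6.1 and Corollary 4.2.6]{DZ} give the LDP on $\mathcal Q$ with the good rate function $H(\gamma_Q\mid\bar\nu)$.

\emph{Step 2: the frozen system.} Replace $G(X_s)$ by $G(X_{\fl s})$ in \eqref{eq:sphere}. Call the solution $(X^n,Y^n)$ and its kernel $Q^{N,n}$. By Lemma \ref{lem:gram}(i) and induction over the grid, the fields have finite moments of all orders. The proof of Lemma \ref{lem:innov} applies without change. It gives a Brownian motion $\hat B$, independent of $W$, such that $Y^n$ solves
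\begin{equation}\label{eq:mkvH}
Y_t=Z_t+\int_0^tb^n_s\,ds
\end{equation}
in $L^2(\Omega_N)$ with $Z=\sigma\hat B$. Here $b^n$ is defined by \eqref{eq:drift} and \eqref{eq:hilbert}.

In any Hilbert space, \eqref{eq:mkvH} is linear on each interval of the grid. As in Lemma \ref{lem:tanaka}, it has a unique solution, which depends continuously on $(e,W,Z)$ in the uniform norm. The construction commutes with isometries. By Lemma \ref{lem:gram}(ii), it defines a continuous map of $\mathcal Q$ to itself. This map is bijective, since $Z=Y-\int_0^\cdot b^n_sds$.

The families $(e,W,Y|_{[0,t]})$ and $(e,W,Z|_{[0,t]})$ have the same closed span. In $L^2(\gamma_Q)$, therefore, $(W,Z)$ is Gaussian and generates the same filtration as $(W,Y)$. Moreover $b^n$ is square integrable. By Lemma \ref{lem:follmer}, the law of $(\theta,Z)$ has entropy $I^n_\sigma(\gamma_Q)$ relative to $\bar\nu$. By Step 1 and the contraction principle, $Q^{N,n}$ satisfies an LDP with this good rate function, which has exactly one zero.

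\emph{Step 3: removing the grid.} Define $\cN'$ like $\cN$, but with $\hat J$ and $\|\cdot\|$ in place of $\bar J$ and $\|\cdot\|_*$. The net argument of Lemma \ref{lem:norm}, with the Gaussian tail bound, shows that $\cN'$ is exponentially tight. We have $G(0)=0$ and
\[
\|G(x)-G(x')\|\le\cN'(1+\|x\|+\|x'\|)^{P-2}\|x-x'\|.
\]
The variables $\sup_t\|W_t\|$ and $\sup_t\|B_t\|$ are exponentially tight as well. Work on the event where all three are at most $L$, and put $w=W+\sigma B$. If $\|X\|\ge2\sup\|w\|$ and $\phi(\|X\|^2)\ge0$, then
\[
\frac d{dt}\|X-w\|^2\le-\phi(\|X\|^2)\|X\|^2+3\|X\|\,\|G(X)\|.
\]
By the growth of $\phi$ this is negative for large $\|X\|$. So $X$ stays in a ball whose radius depends only on $L$. Apply Gronwall's lemma up to the first time when $\|X-X^n\|=1$. It gives
\[
\sup_t\big(\|X_t-X^n_t\|+\|Y_t-Y^n_t\|\big)\le c(L)\Big(\frac1n+\Big(\frac1N\sum_io_n(w^i)^2\Big)^{1/2}\Big)
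\]
whenever the right side is less than $1$. Now $o_n(w^i)$ is at most $(T/n)^{1/4}$ times the $\frac14$-H\"older norm of $w^i$, so the bracket is negligible by Fernique's theorem. Hence the uniform distance between $Q^N$ and $Q^{N,n}$ is negligible, and Proposition \ref{prop:approx} applies.

\emph{Step 4: the rate function.} By Lemma \ref{lem:rates}(ii), the limit \eqref{eq:gammalim} is at most $I_\sigma(\gamma_Q)$. For the converse, let $Q^n\to Q$ along a subsequence, with $I^n_\sigma(\gamma_{Q^n})$ bounded. By Lemmas \ref{lem:gram}(i) and \ref{lem:rates}(i), the laws $\gamma_{Q^n}$ have bounded entropy. They are therefore tight, and they converge weakly to $\gamma_Q$. Realize them on one space with almost sure convergence. The second moments converge, so the convergence holds in $L^2$ at each time. It is uniform in time by equicontinuity of the kernels. By Lemma \ref{lem:gram}(i) the spin processes converge uniformly in $L^2$, and Lemma \ref{lem:rates}(iii) gives the reverse inequality.

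Finally let $\sigma=0$, and compare with the system with noise level $1/n$. The argument of Step 3 bounds the error by $c(L)/n$. Proposition \ref{prop:approx} completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:approx}}

The $Z^{N,n}$ are exponentially good approximations of $Z^N$. By \cite[Theorem 4.2.16(a)]{DZ}, $Z^N$ satisfies a weak LDP with the rate function \eqref{eq:gammalim}. The full LDP and the goodness of $I$ follow from exponential tightness \cite[Lemma 1.2.18]{DZ}, which we now check.

Fix $M\ge1$ and $k\in\mathbb N$. Choose $n$ such that $\PP(d(Z^N,Z^{N,n})>1/k)\le e^{-(kM+1)N}$ for large $N$. Cover the compact set $\{I^n\le kM+1\}$ by finitely many open balls of radius $1/k$. Let $A_k$ be the union of the closed balls with the same centers and radius $2/k$. Then $\PP(Z^N\notin A_k)\le e^{-kMN}$ for large $N$. After adding finitely many such balls to $A_k$, this holds for all $N$. The set $\bigcap_kA_k$ is closed and totally bounded, hence compact, and $Z^N$ misses it with probability at most $2e^{-MN}$.

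Being the good rate function of an LDP, $I$ has a zero. Given $\delta>0$, choose $n$ such that $\PP(d(Z^N,Z^{N,n})>\delta)$ decays exponentially, and let $z_n$ be the zero of $I^n$. Then $\PP(d(Z^N,z_n)>2\delta)$ decays exponentially too. By the lower bound, all zeros of $I$ lie within $2\delta$ of $z_n$. Since $\delta$ is arbitrary, there is only one. \qed

\end{document}
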